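\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmintr}{Theorem}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bfb}{\mathbf b}
\newcommand{\bfc}{\mathbf c}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Int}{\mathrm{Int}}

\begin{document}

\title{Minimal flows on odd-dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed connected manifold of dimension at least five with a free circle action carries a smooth vector field all of whose orbits are dense. In particular, the spheres $S^5,S^7,\ldots$ carry smooth minimal flows.

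The construction takes place on the boundary of the space of vector fields without trapped orbits. A Wilson plug is a limit of such vector fields with arbitrarily prescribed monodromy, and a suitable monodromy recreates the plugs in a new position.
\end{abstract}

\maketitle


\section{Introduction\label{sec:intro}}

Smale \cite{sm59} contracted the group of compactly supported diffeomorphisms of the two-disc by passing to vector fields without trapped orbits. Buck, Schmidt and Zehmisch \cite{bsz26} call such vector fields vertically convex. They describe their space, and its contact analogue going back to Eliashberg and Hofer \cite{eh94}, by means of the monodromy, the map from entrance to exit. This paper is about the boundary of that space, near which the monodromy turns out to be unconstrained. We use this freedom for a problem in which trapping has to be excluded on all scales at once.

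A flow on a closed manifold is {\bf minimal} if all its orbits are dense. Equivalently, no orbit is trapped in the complement of any open ball. The question whether $S^3$ carries a minimal flow goes back to Gottschalk \cite{go58} and was taken up by Smale \cite{sm00}. To our knowledge, no sphere other than the circle was known to carry one.

Building on the method of Anosov and Katok \cite{ak70}, Fathi and Herman \cite{fh77} obtained minimal diffeomorphisms on manifolds with a locally free circle action, and minimal flows on manifolds with a locally free action of the two-torus. Spheres admit no action of the second kind. The plugs of Wilson \cite{wi66}, Schweitzer \cite{sch74} and K.~Kuperberg \cite{ku94} remove closed orbits, but they leave proper compact invariant sets behind. On the rigid side, Fish and Hofer \cite{fiho23} proved that a Hamiltonian flow on a compact regular energy level in $\R^4$ is never minimal.

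We answer Gottschalk's question for all odd-dimensional spheres beyond $S^3$.

\begin{thmintr}
\label{thmintr:spheres}
For every $k\geq2$ the sphere $S^{2k+1}$ carries a minimal flow of class $C^{\infty}$.
\end{thmintr}

In view of the Hopf action, this is a special case of:

\begin{thmintr}
\label{thmintr:circle}
Every closed connected smooth manifold of dimension at least five with a free smooth circle action carries a minimal flow of class $C^{\infty}$.
\end{thmintr}

For instance, $S^1\times N$ carries a minimal flow for every closed connected manifold $N$ of dimension at least four. The three-sphere is not covered, see Remark \ref{rem:scope}.

The proof starts from a gradient-like vector field with two Wilson plugs that together trap all orbits. By Proposition \ref{prop:opening}, an arbitrarily small perturbation replaces the plugs by flow boxes with any monodromy we like. The plugs are placed along the floor and the ceiling of a {\it chamber}, an immersed flow box that passes through its own interior in the shape of spiral staircases. In Proposition \ref{prop:regeneration} we find a monodromy that turns the staircases into two new plugs, spreads these along a new chamber of the same kind, and leads the way into the new plugs through a given open set. The procedure can therefore be repeated, and the limit flow is minimal.

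Two ingredients have close predecessors. Proposition \ref{prop:cheap} is a variant of the theorem of Berger, Gourmelon and Helfter \cite{bgh25} that every diffeomorphism isotopic to the identity is a renormalisation of a map close to the identity. We give a full proof in our setting, which uses their idea of a closed Lie algebra containing eigenvectors. The idea of letting a plug pass through itself is due to Kuperberg \cite{ku94}.


\section{Fixing the framework}
\label{sec:framework}

Let $M$ be a closed connected manifold of dimension $n+1\geq5$ with a free action of $S^1=\R/\Z$. All objects are smooth, and spaces of vector fields carry the $C^{\infty}$-topology. We write $X\sim X'$ if the vector fields $X$ and $X'$ differ by a positive function. We denote by $Y$ the nowhere vanishing vector field on $M$ specified in Section \ref{subsec:model}, and by $\varphi^t$ its flow. A {\bf segment} is a compact piece of a $Y$-orbit.


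\subsection{Boxes and monodromy}
\label{subsec:boxes}

A {\bf box} is an embedding $N\times I\ra M$ that takes $\partial_z$ to a positive multiple of $Y$. Here $N$ is an $n$-manifold and $I$ is a compact interval with coordinate $z$. The bottom and the top are the {\bf ends} of the box.

A vector field on $N\times I$ that equals $\partial_z$ outside a compact subset of the interior can be {\bf inserted} into $Y$ along the box. As in \cite{bsz26}, it is called {\bf vertically convex} if each of its orbits runs from the bottom to the top. The resulting compactly supported diffeomorphism of $N$ is its {\bf monodromy}. The following is the smooth flow-box theorem, cf.\ \cite[Section~6.2]{bsz26}.

\begin{lem}[Flow boxes]
\label{lem:flowbox}
If $X$ and $X'$ are vertically convex with the same monodromy, then $g_*X\sim X'$ for a diffeomorphism $g$ with compact support in the interior of $N\times I$.
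\end{lem}

\begin{proof}
Rescale both fields on a compact subset of the interior so that all transit times equal the length of $I$. Follow $X$ backwards to the bottom and then $X'$ forwards for the same time.
\end{proof}

For a manifold $\Sigma$ without boundary let $\DD(\Sigma)$ be the group of time-$1$ maps of compactly supported isotopies. Let $\Sigma\subset M$ be a hypersurface transverse to $Y$ and $h\in\DD(\Sigma)$. We write
\[
Y_h
\]
for the result of inserting a vertically convex field with monodromy $h$ along a thin box adjacent to $\Sigma$, called a {\bf collar}. If $h$ is a product of factors with disjoint supports, each factor may have its own collar, on either side of $\Sigma$. By Lemma \ref{lem:flowbox}, these choices change $Y_h$ only by rescaling and by a diffeomorphism supported near $\Sigma$.


\subsection{Pushes}

A monodromy that is undone further along the flow merely moves what lies in between.

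\begin{lem}[Push]
\label{lem:push}
Let $N\times[0,1]$ be a box with both ends in $\Sigma$, and let $k\in\DD(N)$. Then there are $h\in\DD(\Sigma)$ supported in the ends and a diffeomorphism $g$ supported in the box such that $g_*Y_h\sim Y$. Between the two collars, $g(x,z)=\big(k(x),z\big)$.
\end{lem}

\begin{proof}
Take an isotopy $k_\tau$ from the identity to $k$. Set $g(x,z)=\big(k_{\tau(z)}(x),z\big)$, where $\tau(z)$ vanishes near the ends and equals $1$ between the collars. The pull-back of $\partial_z$ is vertical outside the collars. It has monodromy $k^{-1}$ in the lower collar and $k$ in the upper one.
\end{proof}

We call $g$ the {\bf push by} $k$. It takes every box disjoint from the two collars to a box. A vector field inserted along such a box is therefore carried along by $g$.


\subsection{The plug}
\label{subsec:plug}

Set
\[
B:=[-2,2]^{n-1}\,,\qquad B_0:=(-1,1)^{n-1}\,,\qquad W:=S^1\times B_0\,,
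\]
and use coordinates $(\theta,r,z)$ on $S^1\times B\times[-2,2]$. Choose the following functions, of which the last two have support in $\{1/2<|z|<3/2\}$:
\begin{enumerate}
\item $\chi\co B\ra[0,1]$, vanishing near $\partial B$, with $\chi^{-1}(1)=\bar B_0$;
\item an even function $\psi\co[-2,2]\ra[0,1]$ with $\psi^{-1}(1)=\{\pm1\}$ such that $1-\psi$ vanishes to infinite order at $\pm1$;
\item an odd function $\omega$ with $\omega\geq0$ for $z<0$ and $\omega=1$ near $z=-1$.
\end{enumerate}
The {\bf plug} is the nowhere vanishing vector field
\[
P:=\chi(r)\,\omega(z)\,\partial_\theta+\big(1-\chi(r)\,\psi(z)\big)\,\partial_z\,,
\]
a version of the one in \cite{wi66}. Its closed orbits fill $S^1\times\bar B_0\times\{\pm1\}$. An orbit that enters over $S^1\times\bar B_0$ never leaves. By the symmetry in $z$, every other orbit that enters leaves directly above its entrance point. An orbit that does not leave in forward time converges to a closed orbit. We call $W\times\{0\}$ the {\bf window} of the plug.


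\subsection{The model field}
\label{subsec:model}

Let $\pi\co M\ra\bar M$ be the quotient map of the circle action. Choose a Morse function on $\bar M$ with one local minimum and one local maximum. Choose a Morse--Smale gradient-like vector field for it that has the standard linear form near the critical points. Choose an invariant connection that is trivial near the critical points, with local fibre coordinate $\theta$. Let $\lambda\co\bar M\ra\R$ equal $-1$ near the minimum and $1$ near all other critical points.

We define $Y$ as the horizontal lift of the gradient-like field plus $\lambda\circ\pi$ times the generator of the action. Then $Y$ is invariant under the action. Its closed orbits $\gamma_i$ are the fibres over the critical points, and every orbit converges to one of them. Let $D_i$ be the disc $\{\theta=0\}$ over a small round ball about the critical point. We write $D_-$ and $D_+$ for the discs over the minimum and the maximum.

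The orbits that project to trajectories from the minimum to the maximum form an open dense subset of $M$. It has finitely many components $\Omega_1,\ldots,\Omega_m$, because the space of these trajectories is the interior of a compact manifold with corners, see \cite{we12}. For spheres one can take a Morse function on complex projective space with even indices only, and then $m=1$.

For each $a\in\{1,\ldots,m\}$ fix a segment in $\Omega_a$ from a point $y_a^-\in D_-$ to a point $y_a^+\in D_+$. For $\tau\geq0$ rotate it by $-\tau$ and prolong it by time $\tau$ at both ends. By the choice of $\lambda$, the result
\[
q_a(\tau)
\]
is a segment from $\rme^{-\tau}y_a^-\in D_-$ to $\rme^{-\tau}y_a^+\in D_+$.

\begin{lem}[Deep segments]
\label{lem:deep}
Let $p\in\Omega_a$, and let $N_\pm$ be neighbourhoods of the centres of $D_\pm$. For all large integers $j$, the segment $q_a(j)$ can be deformed through segments from $N_-$ to $N_+$ into one that contains $p$ at time distance at least $1$ from its end points.
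\end{lem}

\begin{proof}
Join a point of $q_a(0)$ to $p$ by a path $x_s$ in $\Omega_a$. As $t\ra\infty$, the points $\pi\big(\varphi^t(x_s)\big)$ converge to the maximum uniformly in $s$. For large $t$ the fibre coordinate of $\varphi^t(x_s)$ is $t+\vartheta(s)$ with a continuous real function $\vartheta$. Hence the times $j-\vartheta(s)$, for large integers $j$, are continuous hitting times of $N_+$. The same holds for $N_-$ in backward time. Normalise $\vartheta$ and its backward analogue so that $s=0$ gives $q_a(j)$.
\end{proof}


\section{Opening and closing the plug}
\label{sec:opening}


\subsection{Programs}

Denote by $R_\alpha$ the rotation of $W$ by $\alpha\in S^1$. A {\bf program} in an open interval $I$ is a pair $(v,Z)$. Here $v\geq0$ is a compactly supported function on $I$, and $Z=(Z_z)_{z\in I}$ is a family of vector fields on $W$ with compact support in $W\times\{v>0\}$. The {\bf output} is the diffeomorphism of $W$ obtained by integrating $Z$ over $I$. The $C^l$-{\bf cost} is
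\[
\|v\|_{C^l}+\big\|v(z)\,(R_{\alpha(z)})_*Z_z\big\|_{C^l(W\times I)}\,,
\qquad\text{where }\alpha'=-1/v\text{ on }\{v>0\}\,.
\]
It does not depend on the constants of integration. We call $h\in\DD(W)$ {\bf cheap} if, for all $I$ and $l$, it is the output of programs in $I$ of arbitrarily small $C^l$-cost.

\begin{prop}
\label{prop:cheap}
Every element of $\DD(W)$ is cheap.
\end{prop}

\begin{proof}
We begin with four observations.
\begin{enumerate}
\item Products of cheap maps are cheap, as one can subdivide $I$.
\item The time-$1$ map of a compactly supported $S^1$-equivariant isotopy is cheap. Indeed, the rotations have no effect on $Z$, and $v$ can be multiplied by a small constant.
\item Given $I$, $l$, a bound on the cost and a compact set in $W$, every diffeomorphism supported in that set and sufficiently close to the identity is the output of a program within the bound. To see this, fix a small $v$ first and use linear interpolation from the identity.
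\item A limit $h$ of cheap maps $h_j$ with support in a common compact set is cheap. Apply (3) to $hh_j^{-1}$ on one half of $I$, and produce $h_j$ on the other half.
\end{enumerate}
Let $\mathfrak r$ be the set of compactly supported vector fields on $W$ all of whose time-$t$ maps are cheap. By (1), (4) and the product formulae for sums and brackets, $\mathfrak r$ is a Lie algebra. It is closed under limits with common compact support, and by (2) it contains the $S^1$-invariant fields. Every element of $\DD(W)$ is a limit of products of time-$t$ maps with common compact support. So it suffices to show that $\mathfrak r$ contains all compactly supported vector fields.

Fix $\rho<1$, and write $r=(r_1,r')$ and $x=r_1/\rho$. On $\{|x|<1\}$ use the coordinate $t=x\,\rme^{1/(1-x^2)}\in\R$. Then
\[
\partial_t=\frac{(1-x^2)^2}{1+x^4}\,\rme^{-1/(1-x^2)}\,\partial_x\,,
\qquad
t\,\partial_t=\frac{x(1-x^2)^2}{1+x^4}\,\partial_x\,.
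\]
The first field extends smoothly by zero, and the second extends smoothly across $x=\pm1$. Let $V=b(r')\,\partial_t$ with a compactly supported function $b$, and let $\phi$ be any function of $\theta$. A suitable cut-off of $-t\,\partial_t$ generates a compactly supported equivariant flow $e_s$ with $(e_s)_*(\phi V)=\rme^{-s}\phi V$. Thus
\[
\exp(\tau\phi V)=e_s^{-1}\circ\exp\big(\tau\rme^{-s}\phi V\big)\circ e_s\,.
\]
Choose $s$ so large that (3) applies to the middle factor, and then apply (2) to the outer factors. This shows $\phi V\in\mathfrak r$.

Let $V'$ be any compactly supported vector field on $B_0$. Choose $\rho$ and $b$ such that the support of $V'$ lies in the interior of $\{|x|<1,\ b=1\}$. Integrate the coefficients of $V'$ in the coordinates $(t,r')$ with respect to $t$, starting from $-\infty$. The resulting field $V''$ has coefficients independent of $t$ for large $t$. It therefore extends smoothly across $x=1$, and we cut it off in $\{x>1\}$. Then $[V,V'']=V'$, so that $\phi V'=[\phi V,V'']\in\mathfrak r$.

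Finally, let $f$ and $u$ be compactly supported functions on $B_0$ with $u=r_1$ near the support of $f$. The identity
\[
\big[\phi f\,\partial_{r_1},\,u\,\partial_\theta\big]=\phi f\,\partial_\theta-\phi'uf\,\partial_{r_1}
\]
shows $\phi f\,\partial_\theta\in\mathfrak r$. Fourier expansion in $\theta$ completes the proof.
\end{proof}


\subsection{Prescribed monodromy}

\begin{prop}[Opening]
\label{prop:opening}
Let $X$ arise from $Y$ by inserting $P$ along finitely many disjoint boxes, and let $\Sigma$ be the union of the windows. For every non-empty open set $U\subset M$ there is a non-empty open set $U_1$, disjoint from the boxes, with the following property.

For every $h\in\DD(\Sigma)$ there are vector fields $X'$ arbitrarily close to $X$ such that
\begin{enumerate}
\item[(a)] $g_*X'\sim Y_h$ for a diffeomorphism $g$ supported in the interiors of the boxes;
\item[(b)] every orbit of $X'$ that meets $U_1$ meets $U$.
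\end{enumerate}
\end{prop}

\begin{proof}
We treat each plug separately. Since $1-\psi$ is flat at $\pm1$, it is $C^l$-close to an even function $v_0\geq0$ that vanishes on $I\cup(-I)$ for a short interval $I$ about $1$, and agrees with $1-\psi$ outside a small neighbourhood of $\pm1$. By Proposition \ref{prop:cheap} there is a program $(v,Z)$ in $I$ of small cost whose output is the restriction of $h$ to the window. Set
\[
\bar v(z):=v_0(z)+v(z)+v(-z)+\delta\,v_1(z)\,,\qquad\delta>0\,.
\]
Here $v_1\geq0$ is an even function supported near $\pm1$. It is chosen to be positive wherever the other three terms all vanish, and to vanish near all $z$ with $Z_z\neq0$. With $\alpha(z):=\int_{-2}^z\omega/\bar v$ define
\[
P':=\chi\,\omega\,\partial_\theta+\big(1-\chi\,(1-\bar v)\big)\,\partial_z+\bar v\,(R_\alpha)_*Z\,.
\]
For small $\delta$ this is $C^l$-close to $P$. Its $\partial_z$-component is positive, so it is vertically convex.

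Off $W\times[-2,2]$ the monodromy of $P'$ is the identity by symmetry. On $W\times[-2,2]$ we have $P'=\bar v\,(\partial_z+Z_z)$ in the coordinates $(\theta-\alpha(z),r,z)$, and $\alpha(2)=0$. Hence the monodromy is $h$, and (a) follows from Lemma \ref{lem:flowbox}.

For (b), suppose first that the $X$-orbit of some point of $U$ leaves the boxes in forward or backward time. By continuity, a small ball $U_1$ about a point of this orbit outside the boxes will do.

Otherwise $U$ contains a point $(\theta_*,r_*,z_*)$ of one of the boxes with $r_*\in B_0$ and $|z_*|<1$. Make the above modifications in $\{|z|>|z_*|\}$. As $\delta\ra0$, the number $\alpha(z_*)$ tends continuously to infinity, so we may assume that it is an integer. The orbit of $P'$ that enters at $(\theta,r)\in W$ then passes through $(\theta,r,z_*)$. Take for $U_1$ a small ball just below the entrance point $(\theta_*,r_*)$.
\end{proof}


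\subsection{Staircases}

Conversely, a monodromy can create a plug. The {\bf staircases} are the two components of the hypersurface
\[
T:=\big\{\theta=4|z|\bmod1\,,\ \ 1/8\leq|z|\leq15/8\big\}\subset S^1\times B\times[-2,2]\,,
\]
which is transverse to $\partial_z$.

\begin{lem}[Closing]
\label{lem:closing}
There are $h\in\DD(\Int T)$ and a diffeomorphism $g$ supported in the interior of $S^1\times B\times[-2,2]$ such that $g_*(\partial_z)_h\sim P$.
\end{lem}

\begin{proof}
Consider the lower half $\{z<0\}$, extended by $\partial_z$ to all $z\in\R$. The upper half is treated in the same way with $-\theta$ in place of $\theta$.

The circle-valued function $u=\theta+4z$ increases along both $\partial_z$ and $P$. Let $X_0$ and $X_1$ be the multiples of these fields on which $\rmd u$ equals $1$, with flows $\varphi_0^\tau$ and $\varphi_1^\tau$. Both fields have $\partial_z$-component in $[0,1/4]$. Therefore the isotopy $\varphi_0^{-\tau}\circ\varphi_1^\tau$, $\tau\in[0,1]$, of the level $\{u=0\}$ has compact support in the part $-7/4\leq z\leq-1/2$ of $\Int T$. Let $h$ be its time-$1$ map.

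Insert this isotopy into $X_0$ along a collar $\{0\leq u\leq\varepsilon\}$, keeping $\rmd u$ equal to $1$. The flow $\varphi_2^\tau$ of the resulting field has the same time-$1$ map on $\{u=0\}$ as $\varphi_1^\tau$. Setting $g:=\varphi_1^\tau\circ\varphi_2^{-\tau}$ on $\{u=\tau\}$ thus defines a conjugacy. It has compact support in $\{-7/4\leq z\leq-1/4\}$.
\end{proof}


\section{Chambers}
\label{sec:chambers}


\subsection{The pattern}
\label{subsec:pattern}

Embed the annulus $A=S^1\times[-2,2]$ in the interior of $D^2$. Fix a closed disc $E\subset S^1\times(-1,1)$ in $A$ and distinct points $x_0,x_1\in\Int E$. Fix disjoint compact intervals $I_0<I_1$ in $(0,1)$, and identify each of them affinely with $[-2,2]$.

The {\bf pattern} $F\subset D^2\times(0,1)$ is the disjoint union of the following closed two-discs:
\begin{enumerate}
\item the two staircases $\{\theta=4|z|,\ 1/8\leq|z|\leq15/8\}$ in each of $A\times I_0$ and $A\times I_1$;
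\item a horizontal copy $F_0$ of $E$ at a level between $I_0$ and $I_1$;
\item for each $a\in\{1,\ldots,m\}$, two consecutive horizontal copies $F_a^-<F_a^+$ of $E$ at levels below $I_0$.
\end{enumerate}
Let $f_1\in F_0$ be the point over $x_1$. For $f\in F$ let $J_f\subset D^2\times(0,1)$ be the vertical open interval of length $\varepsilon$ centred at $f$. We fix $\varepsilon$ so small that these intervals have disjoint closures. We also require that they stay in the interior of $A\times I_j$ for the staircases, and avoid the levels $I_0\cup I_1$ for the other discs.


\subsection{Admissible chambers}

A {\bf chamber} is an immersion
\[
\bfc\co S\times[0,1]\longrightarrow M
\]
that takes $\partial_z$ to a positive multiple of $Y$ and embeds $S\times\{0,1\}$. Here $S$ is a connected $n$-manifold without boundary. The images of $S\times\{0\}$ and $S\times\{1\}$ are the {\bf floor} and the {\bf ceiling}. For $K\subset S$ we write $|K|:=\bfc\big(K\times[0,1]\big)$, so that $|s|$ is a segment for $s\in S$.

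A {\bf link} from $s$ to $s'$ is a segment of positive length from $\bfc(s,1)$ to $\bfc(s',0)$. The links form an $n$-manifold $Q$, and the two projections $Q\ra S$ are local diffeomorphisms. For $K\subset Q$ we denote the union of the corresponding segments by $|K|$ as well.

A chamber is {\bf admissible} if it satisfies the following three conditions.
\begin{enumerate}
\item[(A1)] For each closed orbit $\gamma_i$ there is an embedding $\iota_i$ of a neighbourhood of the centre $0\in D_i$ into $S$ such that $|\iota_i(y)|\subset\varphi^{(-1/4,1/4)}(y)$ for all $y$.
\item[(A2)] There are an open cube $C\subset\R^{n-2}$, a box and two embeddings
\[
\bfb\co D^2\times C\times[0,1]\ra M\,,\qquad
\iota\co D^2\times C\ra S\,,\qquad
\kappa\co F\times C\ra S
\]
with these properties. The segments $|\iota(x,w)|$ are embedded, pairwise disjoint and disjoint from the closed orbits. The segment of $\bfb$ over $(x,w)$ lies in the interior of $|\iota(x,w)|$. Moreover,
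\[
|\kappa(f,w)|\subset\bfb\big(J_f\times\{w\}\big)\qquad\text{for all }(f,w)\in F\times C\,.
\]
\end{enumerate}
By (A1), the segment $q_a(\tau)$ determines a link for all large $\tau$, after its end points are moved by time less than $1/4$. We denote this link by $q_a(\tau)$, too. By (A2), for $(x,w)\in E\times C$ the segment of $\bfb$ over $(x,w)$ contains a link $\ell_a(x,w)$ from $\kappa\big(F_a^-\times C\big)$ to $\kappa\big(F_a^+\times C\big)$.
\begin{enumerate}
\item[(A3)] For each $a$, the links $\ell_a(x,w)$ lie in the same component of $Q$ as the links $q_a(\tau)$ with $\tau$ large.
\end{enumerate}
Thus, an admissible chamber passes through its own interior in the shape of $F\times C$. By Lemma \ref{lem:deep} and (A3), every point of $\Omega_a$ is an interior point of a link in the component of $\ell_a$.


\subsection{General position}

The next lemma is the only place where $n\geq4$ is essential.

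\begin{lem}
\label{lem:genpos}
Let $L\subset M$ be a finite union of compact submanifolds of dimension at most two. Finitely many paths in $S$ or $Q$, each with distinct end points, can be perturbed relative to the end points into embedded arcs such that the $Y$-orbits belonging to their interior points are pairwise distinct and miss $L$.
\end{lem}

\begin{proof}
The points of $S$ or $Q$ whose orbit meets $L$ form a countable union of smooth images of manifolds of dimension at most two. The pairs of points that belong to the same orbit form a countable union of graphs of local diffeomorphisms. Since $1+2<n$, the claim follows from transversality and Baire's theorem.
\end{proof}

A {\bf tree of discs} in an $n$-manifold is obtained from a point, the {\bf root}, by successively attaching finitely many embedded closed discs of dimension one or two. Each disc meets the union of the root and the previous discs in exactly one point.

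\begin{lem}[Engulfing]
\label{lem:engulf}
Let $N$ be an open neighbourhood of a tree of discs $K$, and let $N'\subset N$ be a neighbourhood of the root. Then $K\subset k(N')$ for some $k\in\DD(N)$.
\end{lem}

\begin{proof}
Contract the last disc radially into a small neighbourhood of its attaching point. Cut off near that point, this extends to an isotopy of $N$ that fixes the previous discs. Induction gives an element of $\DD(N)$ that maps $K$ into $N'$. Take its inverse.
\end{proof}


\subsection{Equipped vector fields}

We call a vector field {\bf equipped} if it arises from $Y$ by inserting $P$ along two disjoint boxes, such that the first window contains the floor and the second window contains the ceiling of an admissible chamber. Its {\bf entrance} is the closure of the set of points in the bottom of the first box that lie below the floor.

\begin{lem}
\label{lem:exist}
Equipped vector fields exist.
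\end{lem}

\begin{proof}
Choose a box $D^2\times C\times[-1,2]$ that misses the closed orbits, and let $\bfb$ be its part over $[0,1]$. Consider the segments of the large box, the closed middle halves of the intervals $\bfb\big(J_f\times\{w\}\big)$, and the segments $\varphi^{[-1/8,1/8]}(y)$ for $y$ near the centre of each $D_i$. They form finitely many $n$-parameter families with pairwise distinct end points. We extend the families slightly beyond their boundaries. They satisfy (A1) and (A2), but their union is not connected.

Fix $w\in C$ and a large $\tau_0$. The space of pairs of consecutive segments on a common orbit is connected. For each $a$ choose a path in it from the pair joined by $\ell_a(x_0,w)$ to the pair joined by $q_a(\tau_0)$. Near its end points the path is to stay in the given families. Now consider the two-discs over $w$, the centres of the $D_i$, the end points of the $q_a(\tau)$ for $\tau\geq\tau_0$, and the two paths of segments just obtained for each $a$. Join the components of this set by further paths of segments, so as to obtain a tree of discs $K$.

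As in Lemma \ref{lem:genpos}, we may assume that all paths are nowhere tangent to $Y$, and that their interior points belong to distinct orbits that miss the other pieces of $K$. Shrink the given families to thin neighbourhoods of $K$ and thicken the paths to bands. The result is an admissible chamber. It remains admissible if $S$ is replaced by any connected open neighbourhood of $K$.

By Lemma \ref{lem:engulf} there is an embedding $S^1\times B\ra S$ such that the image of $W$ contains $K$. Insert $P$ along thin boxes around the corresponding solid tori in the floor and in the ceiling, and replace $S$ by the image of $W$.
\end{proof}

\begin{lem}
\label{lem:trapped}
Every orbit of an equipped vector field converges in forward time to a closed orbit of one of the two plugs.
\end{lem}

\begin{proof}
Otherwise the orbit leaves each plug that it enters, directly above the entrance point. Outside the two boxes it then follows a single $Y$-orbit. That orbit converges to some $\gamma_i$, and by (A1) it crosses the floor infinitely often. So the given orbit enters the first plug below its window and is trapped, a contradiction.
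\end{proof}


\section{Regeneration}
\label{sec:regeneration}


\subsection{The statement}

\begin{prop}[Regeneration]
\label{prop:regeneration}
Let $\Sigma$ be the union of the floor and the ceiling of an admissible chamber, and let $U_1\subset M$ be open and non-empty. Then there are $h\in\DD(\Sigma)$, arbitrarily thin collars and a diffeomorphism $g$ of $M$ such that
\begin{enumerate}
\item[(a)] $g_*Y_h$ is a positive multiple of an equipped vector field, whose entrance we denote by $\Gamma'$;
\item[(b)] every orbit of $Y_h$ meets the floor of the given chamber;
\item[(c)] every orbit of $Y_h$ that meets $g^{-1}(\Gamma')$ meets $U_1$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. We use two slices of the box $\bfb$. In the first slice the staircases are closed to plugs, and a first push brings $U_1$ underneath them. A second push spreads the plugs along a thin part of the old chamber. A third push moves the second slice, whose staircases are still intact, into the gap between the two plugs.


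\subsection{Three trees}
\label{subsec:trees}

Fix distinct points $w_0,w_1\in C$ and set $\Delta_j:=\iota\big(D^2\times\{w_j\}\big)$. Write $\iota_\pm$ for the embeddings of (A1) that belong to $D_\pm$. Choose $\tau_0$ so large that $q_a(\tau)$ is a link for all $\tau\geq\tau_0$ and all $a$, and that the radial arcs
\[
R_a^\pm:=\iota_\pm\Big(\big\{\rme^{-\tau}y_a^\pm\mid\tau\geq\tau_0\big\}\cup\{0\}\Big)
\]
have $|R_a^\pm|$ disjoint from $|\Delta_0|\cup|\Delta_1|$.

Let $L$ consist of the closed orbits and the parts of the floor over $\Delta_0$, $\Delta_1$ and the $R_a^\pm$. The orbits that meet $L$ form a null set. Hence we can choose $p\in U_1\cap\Omega_b$, for some $b$, whose orbit misses $L$. We add $p$ to $L$. Let $q_p$ be a link in the component of $\ell_b$ that contains $p$ in its interior.

Using (A3) and the connectedness of $S$, choose
\begin{enumerate}
\item a path in $Q$ from $q_p$ to $\ell_b(x_0,w_0)$;
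\item for each $a$, a path $\rho_a$ in $Q$ from $\ell_a(x_0,w_1)$ to $q_a(\tau_0)$;
\item paths in $S$ from $\iota(x_0,w_0)$ to each point $\iota_i(0)$, and to each of the five discs in $\kappa\big(F\times\{w_1\}\big)$ that come from the staircases and from $F_0$;
\item a path in $S$ from $\kappa(f_1,w_0)$ to $\Delta_1$.
\end{enumerate}
Put all of them in general position by Lemma \ref{lem:genpos}. We obtain three trees of discs.
\begin{itemize}
\item The tree $K_1\subset Q$ has root $q_p$. It consists of the path (1) and the disc $\ell_b\big(E\times\{w_0\}\big)$.
\item The tree $K_2\subset S$ has root $\iota(x_0,w_0)$. It consists of the paths (3), the arcs $R_a^\pm$, both projections of each $\rho_a$, and $\kappa\big(F\times\{w_1\}\big)$.
\item The tree $K_3\subset S$ has root $\kappa(f_1,w_0)$. It consists of the path (4) and $\Delta_1$.
\end{itemize}
The segments over each tree are embedded and pairwise disjoint. For the two projections of one point of $\rho_a$ this holds because they are separated by a link on an orbit that is not closed. In all other cases it follows from (A1), (A2) and general position. For the same reasons,
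\begin{gather*}
|K_1|\cap|K_3|=\emptyset\,,\qquad
|K_1|\cap|K_2|\subset|K_1|\cap|\Delta_0|=\big|\ell_b(E\times\{w_0\})\big|\,,\\
|K_2|\cap|\Delta_0|=|\iota(x_0,w_0)|\,,\qquad
|K_3|\cap|\Delta_0|=|\kappa(f_1,w_0)|\,,\\
|K_2|\cap|K_3|=\big|\kappa(F\times\{w_1\})\big|\,.
\end{gather*}

By compactness these relations persist for small neighbourhoods. That is, there are open neighbourhoods $N_j$ of $K_j$ such that the following holds for every sufficiently small closed cube $\bar C\subset C$ centred at $w_0$.
\begin{enumerate}
\item[(i)] The segments over $N_j$ form a box $\BB_j$ with ends in $\Sigma$. For $j<j'$ the closure of $\BB_j$ is disjoint from the closures of the ends of $\BB_{j'}$.
\item[(ii)] Consider the slice $\bfb\big(D^2\times\bar C\times[0,1]\big)$. The box $\BB_1$ meets it only below the levels $I_0$. The box $\BB_2$ meets it only in entire vertical segments, over a small neighbourhood of $(x_0,w_0)$. The box $\BB_3$ meets it only in segments $|\kappa(f,w)|$ with $(f,w)$ near $(f_1,w_0)$.
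\item[(iii)] If $y\in N_2$ and $|y|$ meets $\BB_3$, then $|y|$ lies on a segment of $\bfb$ near the slice over $w_1$, and this segment is contained in the interior of a segment of $\BB_3$. If moreover $y$ is one end of a link on $\rho_a$, the same segment of $\bfb$ contains the link and the segment over its other end.
\end{enumerate}
All collars below are taken so thin that they inherit these properties of the ends, and those of $\BB_2$ and $\BB_3$ so thin that they miss the segments of $\bfb$ named in (ii) and (iii).


\subsection{Four modifications}
\label{subsec:modifications}

In the coordinates of $\BB_1$ we have $p=(q_p,z_p)$ with $0<z_p<1$. Choose a neighbourhood $N_1'$ of $q_p$ with $N_1'\times\{z_p\}\subset U_1$. By Lemma \ref{lem:engulf} there is $k_1\in\DD(N_1)$ with $K_1\subset k_1(N_1')$. We now fix $\bar C$ so small that also
\[
\ell_b\big(E\times\bar C\big)\subset k_1(N_1')\,.
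\]
Identify $\bar C$ affinely with $[-2,2]^{n-2}$, and let $C_0\subset\bar C$ correspond to $(-1,1)^{n-2}$. Then $A\times\bar C=S^1\times B$, and
\[
S':=\Int E\times C_0
\]
is an open subset of $W$. Consider the two boxes
\[
\PP_j:=\bfb\big(A\times\bar C\times I_j\big)\,,\qquad j=0,1\,.
\]

{\it Closing.} By (A2), each $\PP_j$ contains a part of the floor that is parallel to its staircases and lies in a thin box around them. Lemmas \ref{lem:flowbox} and \ref{lem:closing} give $h_0\in\DD(\Sigma)$ supported in these parts of the floor, and a diffeomorphism $g_0$ supported in the interior of $\PP_0\cup\PP_1$. Up to a positive factor, $g_0$ takes $Y_{h_0}$ to $Y$ with the plug inserted along $\PP_0$ and $\PP_1$.

{\it Fetching.} Let $g_1$ be the push by $k_1$ in $\BB_1$, with collars that miss the level $z_p$.

{\it Spreading.} By Lemma \ref{lem:engulf} there is $k_2\in\DD(N_2)$ such that
\[
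K_2\subset O:=k_2\big(\iota(S')\cap N_2\big)\,.
\]
Let $g_2$ be the push by $k_2$ in $\BB_2$.

{\it Stacking.} Let $N_3'\subset N_3$ be a small neighbourhood of $\kappa(f_1,w_0)$ in $\kappa\big(F_0\times C_0\big)$. By (ii) we may assume that the segments of $\bfb$ through $|N_3'|$ lie over $S'$ and miss $\BB_2$. By Lemma \ref{lem:engulf} there is $k_3\in\DD(N_3)$ with $k_3(K_3)\subset N_3'$. Let $g_3$ be the push by $k_3$ in $\BB_3$.

Let $h_1,h_2,h_3\in\DD(\Sigma)$ be the monodromies that Lemma \ref{lem:push} assigns to the three pushes. By (i) and (ii), the support of each $g_j$ misses the collars of all $h_{j'}$ with $j'>j$. In particular, $h_0,\ldots,h_3$ have disjoint supports. Set
\[
h:=h_0h_1h_2h_3\,,\qquad g:=g_3\circ g_2\circ g_1\circ g_0\,.
\]
The maps $g_0,\ldots,g_3$ remove the four monodromies one after the other. The boxes $\PP_j$ miss $\BB_1$ and the collars of $h_2$ and $h_3$, and $g_2$ fixes the collars of $h_3$. Therefore $g_*Y_h$ is a positive multiple of $Y$ with the plug inserted along the two disjoint boxes
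\[
\PP_j':=(g_3\circ g_2)(\PP_j)\,,\qquad j=0,1\,.
\]


\subsection{The new chamber}

For $s\in S'$ let $\sigma(s)$ be the segment of $\bfb$ over $s$ from the window of $\PP_0$ to the window of $\PP_1$. Then $g_2\big(\sigma(s)\big)$ is again a segment. By (i) and (ii), it either misses the collars of $h_3$, or it equals $\sigma(s)$ and crosses $\BB_3$ from bottom to top. In both cases its end points are joined by a piece of orbit of $Y_{h_3}$, which depends smoothly on $s$. The image of this piece under $g_3$ is a segment $|s|'$ from the window of $\PP_0'$ to the window of $\PP_1'$. The segments $|s|'$, $s\in S'$, define a chamber $\bfc'$. We show that it is admissible.

Consider the embedding
\[
\jmath:=\iota^{-1}\circ k_2^{-1}\co O\longrightarrow S'\,.
\]
For $y\in O$ we have $g_2\big(\sigma(\jmath(y))\big)\subset|y|$, and $|y|$ misses the collars of $h_3$. Hence
\begin{equation}
\label{eq:inside}
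|\jmath(y)|'\subset g_3\big(|y|\big)\qquad\text{for all }y\in O\,.
\end{equation}

{\it Condition} (A1). If $y$ is near one of the points $\iota_i(0)$ or lies on an arc $R_a^\pm$, then $|y|$ misses $\BB_3$. So \eqref{eq:inside} gives (A1) with $\iota_i':=\jmath\circ\iota_i$.

{\it Condition} (A2). For a small cube $C'$ about $w_1$ set
\[
\bfb':=g_3\circ\bfb\,|_{D^2\times C'\times[0,1]}\,,\qquad
\kappa':=\jmath\circ\kappa\,|_{F\times C'}\,.
\]
Then $\bfb'$ is a box, and \eqref{eq:inside} yields $|\kappa'(f,w)|'\subset\bfb'\big(J_f\times\{w\}\big)$.

The segment of $\bfb'$ over $(x,w)$ lies in $|k_3(\iota(x,w))|$, and $k_3(\iota(x,w))\in N_3'$. It therefore lies in the interior of a unique $\sigma(s)$. Setting $\iota'(x,w):=s$ defines an embedding $\iota'\co D^2\times C'\ra S'$. For these $s$ the segment $\sigma(s)$ misses $\BB_2$, and its end points lie outside $\BB_3$, so that $|s|'=\sigma(s)$. These segments lie in the old box $\bfb$. Hence they are embedded, pairwise disjoint and disjoint from the closed orbits.

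{\it Condition} (A3). Consider a link on $\rho_a$ or a link $q_a(\tau)$ with $\tau\geq\tau_0$, from $y$ to $y'$ say. Both $y$ and $y'$ lie in $K_2\subset O$. By (iii) there are two cases. Either $|y|$ and $|y'|$ both miss $\BB_3$, or they lie, together with the link, on one segment that $g_3$ maps to a segment. In both cases \eqref{eq:inside} provides a link of $\bfc'$ from $\jmath(y)$ to $\jmath(y')$, and it depends continuously on the given link. We obtain a path of links of $\bfc'$ that starts at the link $\ell_a(x_0,w_1)$ of $\bfb'$ and ends with the links $q_a(\tau)$ of $\bfc'$.

This proves part (a) of Proposition \ref{prop:regeneration}.


\subsection{The orbits}

We have $g^{-1}(\PP_j')=\PP_j$. By Lemma \ref{lem:trapped}, every orbit of $Y_h$ converges to a closed orbit contained in $\PP_0$ or $\PP_1$. Since $Y$ has no such closed orbit, this closed orbit passes through a collar of $h_0$. It thus crosses the floor of the old chamber transversally, and so does every orbit converging to it. This proves (b).

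For (c), consider the vector field $(g_1\circ g_0)_*Y_h$. The set $(g_1\circ g_0)(U_1)$ contains the hypersurface $k_1(N_1')\times\{z_p\}$ in $\BB_1$. Hence it meets each link $\ell_b(x,w)$ with $(x,w)\in E\times\bar C$. By (ii), the segment of $\bfb$ from such a link up to the bottom of $\PP_0$ misses the collars of $h_2$ and $h_3$. It is therefore a piece of orbit of $(g_1\circ g_0)_*Y_h$.

Consequently, every orbit of this field through the part of the bottom of $\PP_0$ over $E\times\bar C$ meets $(g_1\circ g_0)(U_1)$. That part of the bottom contains $(g_3\circ g_2)^{-1}(\Gamma')$. This proves (c), and the proof of Proposition \ref{prop:regeneration} is complete.\qed


\section{Passing to the limit}
\label{sec:limit}


\subsection{One open set}

Let $\CC$ be the set of vector fields on $M$ that some diffeomorphism takes to a positive multiple of an equipped vector field. It is non-empty by Lemma \ref{lem:exist}. For an open set $U\subset M$ let $\mathcal N(U)$ be the set of vector fields all of whose orbits meet $U$. Since $M$ is compact, $\mathcal N(U)$ is open.

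\begin{prop}
\label{prop:dense}
For every non-empty open set $U\subset M$, the set $\CC\cap\mathcal N(U)$ is dense in $\CC$.
\end{prop}

\begin{proof}
Let $X\in\CC$, and let $\Gamma$ be the compact set that corresponds to the entrance. We claim that there is $X'\in\CC$ arbitrarily close to $X$, with entrance $\Gamma'$, such that
\begin{enumerate}
\item every orbit of $X'$ meets $\Gamma$;
\item every orbit of $X'$ through $\Gamma'$ meets $U$.
\end{enumerate}
For this we may assume that $X$ is itself equipped. Take $U_1$ from Proposition \ref{prop:opening}, and then $h$ from Proposition \ref{prop:regeneration}. Extended by the identity, $h$ is a monodromy on the two windows. Proposition \ref{prop:opening} gives $X'$ close to $X$ that is equivalent to $Y_h$ by a diffeomorphism supported in the interiors of the two boxes. This diffeomorphism fixes $U_1$ and $\Gamma$.

Part (a) of Proposition \ref{prop:regeneration} shows $X'\in\CC$. An orbit of $Y_h$ that meets the floor has entered the first box through $\Gamma$, so (1) follows from part (b). Finally, (2) follows from part (c) and Proposition \ref{prop:opening}~(b).

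Since $\Gamma'$ is compact and $U$ is open, property (2) persists for all vector fields near $X'$. Apply the claim once more, now to $X'$. It gives $X''\in\CC$ arbitrarily close to $X'$ all of whose orbits meet $\Gamma'$. Hence $X''\in\mathcal N(U)$.
\end{proof}


\subsection{All open sets}

\begin{proof}[{\bf Proof of Theorem \ref{thmintr:circle}}]
The closure $\bar\CC$ of $\CC$ in the Fr\'echet space of smooth vector fields is a non-empty complete metric space. Let $(U_j)$ be a countable basis of non-empty open subsets of $M$. By Proposition \ref{prop:dense}, each set $\bar\CC\cap\mathcal N(U_j)$ is open and dense in $\bar\CC$. By Baire's theorem these sets have a common element. Every orbit of this smooth vector field meets every $U_j$, so its flow is minimal.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thmintr:spheres}}]
The Hopf action on $S^{2k+1}$ is free, and $2k+1\geq5$.
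\end{proof}

\begin{rem}[Scope of the method]
\label{rem:scope}
The circle action enters only through the model field of Section \ref{subsec:model}. The bound on the dimension enters through Lemma \ref{lem:genpos}. In dimension three, arcs can separate a cross-section, and the trees of Section \ref{subsec:trees} can no longer be kept apart by general position. Thus the argument does not decide whether $S^3$ carries a minimal flow. Nor does it decide whether every closed manifold of dimension at least five with vanishing Euler characteristic does.
\end{rem}


\end{document}
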